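\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Best}{\operatorname{Best}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ua}{\underline{a}}
\newcommand{\oa}{\overline{a}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Fictitious Play in Supermodular Games:\\ Generic Convergence, Stochastic Stability and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper is concerned with the long-standing question whether fictitious play converges in finite supermodular games. We show that the answer is negative in general and positive generically. For any numbers of players and actions, fictitious play reaches a strict equilibrium in finite time for an open, dense and full-measure set of supermodular games. In every nondegenerate strictly supermodular game, it does so almost surely under arbitrarily small payoff noise, and in continuous time from almost every initial belief. The proofs rest on the fact that a small upward push carries a play above all actions that recur in the unpushed play. We further construct a two-player strictly supermodular game in which fictitious play never meets a tie and stays away from all Nash equilibria.
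\end{abstract}

\section{Introduction}

Fictitious play, proposed by Brown \cite{Brown}, is the basic model of learning in games. At every stage, each player chooses a best reply to the empirical frequencies of the past actions of the others. These frequencies approach the set of Nash equilibria in two-player zero-sum games (Robinson \cite{Rob}) and in potential games (Monderer and Shapley \cite{MS}). On the other hand, Shapley \cite{Sha} found a $3\times3$ game in which they cycle forever.

Many economic models, such as price competition, coordination and technology adoption on networks, give rise to \textit{supermodular games} (see \cite{Top,MR1}). In these games a higher action of one player increases the gain of the others from acting higher. Fictitious play is then a monotone dynamical system with respect to stochastic dominance, and it has been asked since the early 1990s whether it converges.

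Earlier work has answered this question under additional restrictions. Milgrom and Roberts \cite{MR1,MR2} proved that play is eventually confined between the smallest and the largest equilibrium, which gives convergence when the equilibrium is unique. Krishna \cite{Kri} treated two-player games with diminishing returns under a particular tie-breaking rule, and Berger \cite{Ber2} extended this to ordinal complementarities without such a rule. Hahn \cite{Hahn1} treated $3\times3$ games, and Berger \cite{Ber1} treated $3\times m$ and $4\times4$ games in continuous time. A general proof was announced in \cite{Hahn2}, but Berger \cite{Ber3} showed that it is flawed and recorded the problem as open.

A different line of work changes the learning rule. If payoffs undergo shocks of fixed size with a smooth density, then the best replies are smoothed and the mean dynamics is a cooperative irreducible differential equation. Convergence of this \textit{stochastic fictitious play} to perturbed equilibria was studied by Hofbauer and Sandholm \cite{HS} and by Bena\"im and Faure \cite{BF}. Their arguments need smoothness and strong monotonicity, and the exact best reply has neither property.

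In the present paper we consider exact best replies, with no restriction on the size of the game and no concavity. We prove that on each line of supermodular games obtained by rewarding higher actions, all but finitely many games lead fictitious play to a strict equilibrium in finite time (Theorem \ref{T1}). Hence generic supermodular games have the fictitious play property (Corollary \ref{C1}). For a fixed nondegenerate strictly supermodular game, convergence holds from almost every initial belief in continuous time, and almost surely under payoff noise of any positive size (Theorem \ref{T2}). To our knowledge, these are the first convergence results for exact best replies in this generality.

Our approach is motivated by the work of Jiang, Sheng and Wang \cite{JSW} on zero-noise limits of cooperative irreducible systems. They observed that an arbitrarily small push in the positive direction takes an unordered chain-transitive set into an attractor lying above the whole set. Since noise supplies such a push at negligible cost, the set cannot survive. Their proof uses the limit set dichotomy of Hirsch \cite{Hir} and linearization, which are unavailable here. We show instead that the pushed play dominates all \textit{time shifts} of the unpushed play in a window around the present, and that this window widens without bound (Propositions \ref{P1} and \ref{P2}). Comparison with time shifts goes back to Hirsch. The new point is that every oscillation of the unpushed play produces a payoff margin, which pays for a wider window. For the instability of mixed equilibria, a special case of this phenomenon, we refer to Echenique and Edlin \cite{EE}.

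Meanwhile, the exceptional games do exist. We construct a two-player strictly supermodular game whose fictitious play has no equilibrium among its limit points (Theorem \ref{T3}). The construction combines Smale's idea of placing arbitrary dynamics on an unordered hyperplane \cite{Sma} with persistent miscoordination, which Foster and Young \cite{FY} used for a coordination game.

Section \ref{S2} fixes the notations, and Section \ref{S3} states the results. In Section \ref{S4} we study the effect of small pushes. The convergence theorems are proved in Section \ref{S5}. Section \ref{S6} gives the counterexample and applies the convergence theorems to it.

\section{Notations and Preliminaries}\label{S2}

There are $N\ge2$ players. Player $i$ has the action set $A_i=\{1,\dots,m_i\}$ with $m_i\ge2$. The set $A=\prod_iA_i$ carries the product order, and upper and lower limits in $A$ are taken coordinatewise. A strictly increasing sequence in $A$ makes at most
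$$M=\sum_i(m_i-1)$$
steps. A \textit{game} is a family $u=(u_i)$ of functions $u_i:A\to\mathbb R$.

Let $X$ be the set of \textit{beliefs} $x=(x_i)$, where $x_i$ is a probability on $A_i$. We write $e_k$ and $e_a$ for the point masses at $k\in A_i$ and $a\in A$, and $\langle x_i\rangle=\sum_kk\,x_i(k)$. Put $\|x-y\|=\max_i\|x_i-y_i\|_1$. We write $x\preceq y$ if $x_i\{\ge k\}\le y_i\{\ge k\}$ for all $i,k$.

Payoffs extend multilinearly to $X$. The \textit{marginal payoffs} are
$$g_{i,k}(x)=u_i(k+1,x_{-i})-u_i(k,x_{-i}),\qquad 1\le k<m_i .$$
We write $g_i=(g_{i,k})_k$ and $g=(g_i)_i$. Inequalities between such arrays, and the addition of a scalar to them, are understood entrywise. For $v\in\mathbb R^{m_i-1}$, let $\Best(v)$ be the set of maximizers of $k\mapsto\sum_{l<k}v_l$ on $A_i$. Thus $\Best(g_i(x))$ is the set of best replies to $x$. A belief $x$ is an \textit{equilibrium} if $\supp x_i\subset\Best(g_i(x))$ for all $i$. A profile $b\in A$ is a \textit{strict equilibrium} if $\Best(g_i(e_b))=\{b_i\}$ for all $i$.

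The game is \textit{supermodular} (resp. \textit{strictly supermodular}) if $g_{i,k}(e_a)$ is nondecreasing (resp. strictly increasing) in $a_j$ for every $j\neq i$.

\begin{lem}\label{Lg}
For a supermodular game there are $C\ge1$ and $c\ge0$, with $c>0$ in the strict case, such that $|g_{i,k}(x)-g_{i,k}(y)|\le C\|x-y\|$ for all $x,y\in X$, and
$$g_{i,k}(y)-g_{i,k}(x)\ge c\sum_{j\ne i}\big(\langle y_j\rangle-\langle x_j\rangle\big)\quad\text{whenever }x\preceq y .$$
\end{lem}
\begin{proof}
Replace $x_j$ by $y_j$ for one $j$ at a time. This gives the first bound. Let $c$ be the least increment of any $g_{i,k}(e_a)$ when one $a_j$, $j\ne i$, is raised by one. Summation by parts shows that each replacement adds at least $c\sum_l(y_j\{\ge l\}-x_j\{\ge l\})=c(\langle y_j\rangle-\langle x_j\rangle)$.
\end{proof}

\begin{lem}\label{Lb}
If $v_l<v'_l$ for all $l$, then $\max\Best(v)\le\min\Best(v')$.
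\end{lem}
\begin{proof}
If $k\in\Best(v)$, $k'\in\Best(v')$ and $k'<k$, then $\sum_{k'\le l<k}v_l\ge0\ge\sum_{k'\le l<k}v'_l$, a contradiction.
\end{proof}

\begin{defn}[Fictitious play]
A \textit{prior} consists of $x^0\in X$ and a weight $W>0$. \textit{Simultaneous fictitious play} is any sequence with
\begin{equation}\label{FP}
a_i^n\in\Best(g_i(x^n)),\qquad x_i^{n+1}=\frac{(W+n)x_i^n+e_{a_i^n}}{W+n+1},\qquad n\ge0 .
\end{equation}
In \textit{alternating fictitious play}, player $i$ uses $x_j^{n+1}$ in place of $x_j^n$ for $j<i$. \textit{Continuous fictitious play} is any solution on $[0,\infty)$ of $\dot x=\alpha-x$, $x(0)=x^0$, where $\alpha(t)\in X$ is measurable and $\supp\alpha_i(t)\subset\Best(g_i(x(t)))$ for all $t$. We call these the three \textit{versions}. A process \textit{settles at} $b\in A$ if $a^n=b$ for all large $n$ (resp. $\alpha(t)=e_b$ for all large $t$).
\end{defn}

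Ties may be broken in any way. If a process settles at $b$, then the beliefs tend to $e_b$, so $e_b$ is an equilibrium. The \textit{classical} priors are those with $W=1$ and $x^0=e_a$, that is, $a$ is an arbitrary first move. A game has the \textit{fictitious play property} \cite{MS} if every simultaneous fictitious play with a classical prior approaches the set of equilibria.

The best reply correspondence is upper semicontinuous with nonempty compact convex values. Hence continuous fictitious plays exist from every $x^0$, and locally uniform limits of them are again continuous fictitious plays (see \cite[Chapter 2]{AC}).

The next notion allows us to treat all versions at once.

\begin{defn}
A \textit{play} of $u$ on $[T,\infty)$ with \textit{bias} $h=(h_{i,k}(t))$ is a pair $(x,\alpha)$ of $X$-valued functions, with $\alpha$ measurable, such that for all $t\ge T$ and all $i$,
$$x(t)=e^{T-t}x(T)+\int_T^te^{s-t}\alpha(s)\,ds,\qquad \supp\alpha_i(t)\subset\Best\big(g_i(x(t))+h_i(t)\big).$$
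We write $\ua_i(t)=\min\supp\alpha_i(t)$ and $\oa_i(t)=\max\supp\alpha_i(t)$.
\end{defn}

Every play satisfies $\|x(t)-x(s)\|\le2|t-s|$. It settles if and only if $\liminf\ua=\limsup\oa$.

\medskip
\noindent\textbf{Remark 2.1.} Continuous fictitious play is a play with bias $0$. For the two discrete versions, put $t_n=\log(W+n)$, $x(t_0)=x^0$ and $\alpha=e_{a^n}$ on $[t_n,t_{n+1})$. Then $x(t_n)=x^n$. By Lemma \ref{Lg}, we obtain a play whose bias is at most $2C/(W+n)$ in absolute value on $[t_n,t_{n+1})$.

\section{Main Results}\label{S3}

We will use the following assumptions.

\medskip
\noindent\textbf{(H1)} The game $u$ is supermodular.

\smallskip
\noindent\textbf{(H2)} The game $u$ is strictly supermodular.

\smallskip
\noindent\textbf{(H3)} For each $b\in A$ and each $i$, the set $\Best(g_i(e_b))$ is a single point $B_i(b)$.

\medskip
\noindent\textbf{Remark 3.1.} Under (H1) some pairs of players may not interact, so games on networks are included. The nondegeneracy condition (H3) makes every pure equilibrium strict. The supermodular games of a given size form a convex cone $\mathcal S$ with nonempty interior, and almost every game in $\mathcal S$ satisfies (H2) and (H3).

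\medskip
For $\delta\in\mathbb R$, let $u^\delta_i(a)=u_i(a)+\delta a_i$. This game has the marginal payoffs $g+\delta$. Our first theorem is as follows.

\begin{thm}\label{T1}
Assume {\rm(H1)}, and fix a version and a prior. Then for all but at most $M$ values of $\delta$ there exist $b\in A$ and a neighborhood of $u^\delta$ in the space of all games with the following property. In each game of this neighborhood, $b$ is a strict equilibrium and every fictitious play settles at $b$.
\end{thm}

\begin{cor}\label{C1}
There is a relatively open and dense set $\mathcal G\subset\mathcal S$, whose complement in $\mathcal S$ is Lebesgue null, such that in every game of $\mathcal G$ every simultaneous or alternating fictitious play with a classical prior settles at a strict equilibrium. In particular, all games of $\mathcal G$ have the fictitious play property.
\end{cor}

We next keep the game fixed. Let $\xi^r_{i,k}$ ($r\ge0$, $k\in A_i$) be independent standard Gaussian variables, and let $\varepsilon>0$. In \textit{noisy fictitious play}, beliefs are updated as in \eqref{FP}, and $a_i^n$ is the smallest maximizer of
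\begin{equation}\label{noisy}
k\mapsto(W+n)\,u_i(k,x^n_{-i})+\varepsilon Z^n_{i,k},\qquad Z^n_{i,k}=\sum_{r<n}\xi^r_{i,k}.
\end{equation}
For two players, this says that each past payoff is recorded with an independent error of size $\varepsilon$. The resulting error in the average payoffs is only of order $\varepsilon n^{-1/2}$.

\begin{thm}\label{T2}
Assume {\rm(H2)} and {\rm(H3)}.
\begin{enumerate}[\rm(i)]
\item Outside a closed Lebesgue null set of initial beliefs, every continuous fictitious play settles at a strict equilibrium.
\item For every prior and every $\varepsilon>0$, noisy fictitious play settles at a strict equilibrium almost surely.
\end{enumerate}
\end{thm}

Neither the genericity in Corollary \ref{C1} nor the noise in Theorem \ref{T2}(ii) can be dropped.

\begin{thm}\label{T3}
There is a symmetric $8\times8$ game satisfying {\rm(H2)} and {\rm(H3)} without the fictitious play property. More precisely, for a suitable first move, simultaneous fictitious play has unique best replies at all stages, and no limit point of its beliefs is an equilibrium.
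\end{thm}

\noindent\textbf{Remark 3.2.} Theorem \ref{T3} concerns the standard simultaneous version. We do not know whether the alternating version can fail to converge in one of the exceptional games.

\section{Small Pushes for Monotone Plays}\label{S4}

In this section (H1) is in force, and $(x,\alpha)$, $(x',\alpha')$ are plays of $u$ on $[T,\infty)$ with biases $h,h'$ and
$$x(T)\preceq x'(T).$$
We think of the second play as the pushed one. Our aim is the inequality
\begin{equation}\label{goal}
\limsup_{t\to\infty}\oa(t)\le\liminf_{t\to\infty}\ua'(t).
\end{equation}
In the proofs we translate time so that $T=0$.

Fix $L\ge1$ and numbers $0=w_0\le w_1\le\cdots$ with $w_{n+1}-w_n\le1$. Put $I_n=[nL,(n+1)L)$ and $w(t)=w_n$ for $t\in I_n$, so that $w(t)\le t$. We say that \textit{domination holds at time $t$} if
\begin{equation}\label{dom}
\ua'(t)\ge\oa(s)\quad\text{for all $s$ with }|s-t|\le w(t).
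\end{equation}

The first lemma shows that domination over long windows traps the pushed play above a pure profile. The trap has the role of the upper dual attractor of \cite{JSW}.

\begin{lem}\label{Ltrap}
Suppose that $w_n\to\infty$ and that domination holds at all times. Suppose also that there is $\zeta>0$ such that, for all $b\in A$ and $s,t\ge0$,
\begin{equation}\label{trap}
g(x(s))\le g(e_b)+\zeta\ \text{ and }\ g(x'(t))\ge g(e_b)-\zeta\quad\Longrightarrow\quad\oa(s)\le\ua'(t).
\end{equation}
Then \eqref{goal} holds.
\end{lem}

\begin{proof}
Let $\nu=\zeta/(2C)$. If $y_j\{\le b_j\}\ge1-\nu$ for all $j$, then $y$ is within distance $2\nu$ of a belief below $e_b$. Hence $g(y)\le g(e_b)+\zeta$ by Lemma \ref{Lg}. Likewise, $g(y)\ge g(e_b)-\zeta$ if $y_j\{\ge b_j\}\ge1-\nu$ for all $j$.

Choose $R>0$ with $e^{-R}<\nu$. Let $t_*$ be any time so large that $w(t_*-R)\ge(M+1)R$. For $p=0,\dots,M+1$, let $b^p$ be the coordinatewise maximum of $\oa$ on $[t_*-pR,t_*]$. This sequence is nondecreasing, so $b^p=b^{p+1}=:b$ for some $p\le M$.

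For each $i$, choose $s_i\in[t_*-pR,t_*]$ with $\oa_i(s_i)=b_i$. Since $\oa\le b$ on $[s_i-R,s_i]$, we have $x_j(s_i)\{\le b_j\}>1-\nu$ for all $j$. Applying \eqref{trap} with $s=s_i$ for each $i$, we obtain
\begin{equation}\label{trap2}
x'_j(t)\{\ge b_j\}\ge1-\nu\ \text{ for all }j\quad\Longrightarrow\quad\ua'(t)\ge b .
\end{equation}
By \eqref{dom}, $\ua'\ge b$ on $[t_*-R,t_*]$. Hence $x_j'(t_*)\{\ge b_j\}>1-\nu$ for all $j$. By \eqref{trap2}, these masses do not decrease as long as they are all at least $1-\nu$, so they stay above $1-\nu$ forever. Thus $\ua'(t)\ge b\ge\oa(t_*)$ for all $t\ge t_*$. Since $t_*$ is an arbitrary large time, \eqref{goal} follows.
\end{proof}

To establish domination, we consider
$$\Theta_{i,k}(t,\sigma)=g_{i,k}(x'(t))+h'_{i,k}(t)-g_{i,k}(x(t+\sigma))-h_{i,k}(t+\sigma).$$
By Lemma \ref{Lb}, domination holds at $t$ if $\Theta_{i,k}(t,\sigma)>0$ for all $i,k$ and all $|\sigma|\le w(t)$.

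\begin{lem}\label{Lshift}
Suppose that domination holds on $[0,\tau)$. Let $t\ge\tau$, $t\in I_n$ and $|\sigma|\le w_n$. Let $\sigma(s)$ be the point of $[-w(s),w(s)]$ nearest to $\sigma$. Then
\begin{equation}\label{shift}
\Theta_{i,k}(t,\sigma)\ge h'_{i,k}(t)-h_{i,k}(t+\sigma)+cG_i-2C\Lambda-2C(t-\tau),
\end{equation}
where
$$\Lambda=\sum_{p=1}^n(w_p-w_{p-1})e^{pL-t},\qquad G_i=\sum_{j\ne i}\int_0^\tau e^{s-t}\big(\langle\alpha_j'(s)\rangle-\langle\alpha_j(s+\sigma(s))\rangle\big)ds .$$
All integrands in $G_i$ are nonnegative.
\end{lem}

\begin{proof}
Let $y$ solve $\dot y(s)=\alpha(s+\sigma(s))-y(s)$ with $y(0)=x(0)$. On each $I_p$ the function $s\mapsto x(s+\sigma(s))$ solves the same equation, so its difference with $y$ decays like $e^{-s}$. The difference vanishes on $I_0$, and at time $pL$ it jumps by at most $2(w_p-w_{p-1})$. Hence $\|y(t)-x(t+\sigma)\|\le2\Lambda$. Now put
$$y'=e^{-t}x'(0)+\int_0^\tau e^{s-t}\alpha'(s)\,ds+\int_\tau^te^{s-t}\alpha(s+\sigma(s))\,ds .$$
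Then $\|y'-x'(t)\|\le2(t-\tau)$. By \eqref{dom}, $\alpha(s+\sigma(s))\preceq\alpha'(s)$ for $s<\tau$. So the integrands in $G_i$ are nonnegative and $y(t)\preceq y'$. Lemma \ref{Lg} gives $g_{i,k}(y')-g_{i,k}(y(t))\ge cG_i$, and \eqref{shift} follows from the Lipschitz bound.
\end{proof}

\noindent\textbf{Remark 4.1.} Let $[0,\tau)$ be the largest interval, possibly empty, on which domination holds. Suppose that $\tau<\infty$, say $\tau\in I_n$. To reach a contradiction, it suffices to find $\mu>0$ such that
\begin{equation}\label{cont}
\Theta_{i,k}(t,\sigma)\ge\mu-2C(t-\tau)\quad\text{for all $i,k$, all $t\in I_n$ with $t\ge\tau$, and all }|\sigma|\le w_n .
\end{equation}
Indeed, domination then holds at $\tau$ and slightly beyond.

\begin{prop}[Persistent pushes]\label{P1}
Suppose that for some $\delta>0$ one has $h'(t)\ge h(s)+\delta$ for all $s,t\ge T$. Then \eqref{goal} holds.
\end{prop}

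\begin{proof}
Take $L=1$ and $w_n=\theta n$ with $\theta=\min\{1,\delta/(8C)\}$. Then $\Lambda\le2\theta$, so \eqref{shift} gives \eqref{cont} with $\mu=\delta/2$. Hence domination holds at all times. By Lemma \ref{Lb}, \eqref{trap} holds with $\zeta=\delta/3$, and Lemma \ref{Ltrap} applies.
\end{proof}

A push given only once fades like $e^{-t}$. In this case the term $G_i$ has to pay for the widening, and we need to know that a play which does not settle keeps oscillating.

Under (H3), fix $\eta\in(0,1]$ such that for all $b\in A$ and all $i$,
\begin{equation}\label{uniq}
\Best(g_i(y)+v)=\{B_i(b)\}\quad\text{if }\max_{j\ne i}\|y_j-e_{b_j}\|_1\le\eta\text{ and }\max_l|v_l|\le\eta .
\end{equation}
Put $\gamma=\eta/8$, and fix $R_0\ge1$ with $2e^{-R_0}<\eta/2$. A pair $(j,k)$ with $2\le k\le m_j$ is called \textit{mixed} on an interval $K$ if
$$\int_K\alpha_j(s)\{\ge k\}\,ds\ge\gamma\quad\text{ and }\quad\int_K\alpha_j(s)\{<k\}\,ds\ge\gamma .$$

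\begin{lem}\label{Lmix}
Assume {\rm(H3)}. Suppose that $|h|\le\eta$ and that $(x,\alpha)$ does not settle. Then for every $i$ and every interval $K\subset[0,\infty)$ of length $3R_0$, some pair $(j,k)$ with $j\ne i$ is mixed on $K$.
\end{lem}

\begin{proof}
Suppose not. For $j\ne i$, let $b_j$ be the largest $k$ with $\int_K\alpha_j\{\ge k\}\ge\gamma$. Then $\int_K\alpha_j\{\ne b_j\}<2\gamma$. On the last two thirds of $K$ we therefore have
$$\|x_j(t)-e_{b_j}\|_1\le2e^{-R_0}+4\gamma<\eta\quad\text{ for all }j\ne i.$$
By \eqref{uniq}, player $i$ plays there only the best reply $b_i$ to $b_{-i}$. Hence $\|x(t)-e_b\|<\eta$ on the last third of $K$, and there each player $j$ plays only $B_j(b)$. This third has length $R_0>2\gamma$, so $B_j(b)=b_j$ for all $j$. Consequently $\alpha(t)=e_b$ as long as $\|x(t)-e_b\|\le\eta$, and this distance then does not increase. The play thus settles at $b$, a contradiction.
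\end{proof}

\begin{prop}[Fading pushes]\label{P2}
Assume {\rm(H2)} and {\rm(H3)}. There are $\kappa,\rho_0>0$, depending only on the game, with the following property. If $(x,\alpha)$ does not settle, $0<\rho\le\rho_0$ and
\begin{equation}\label{fade}
|h(t)|\le\kappa\rho,\qquad h'(t)\ge\rho e^{T-t}-\kappa\rho\qquad\text{for all }t\ge T,
\end{equation}
then \eqref{goal} holds.
\end{prop}

\begin{proof}
Put
$$L=3R_0(M+1),\quad\beta=\frac{e^{-L}}{4C},\quad\theta=\min\Big\{1,\frac{ce^{-2L}}{8C}\Big\},\quad\kappa=\frac{e^{-2L}}8\min\{1,c\beta\},\quad\rho_0=\gamma .$$
Let $w_1=\beta\rho$ and $w_{n+1}=w_n+\theta\min\{w_n,\gamma\}$ for $n\ge1$. Then $w_n\to\infty$. We verify \eqref{cont}, using the notations of Lemma \ref{Lshift} and Remark 4.1.

We claim that for $n\ge2$,
\begin{equation}\label{gain}
G_i\ge e^{-2L}\omega,\qquad\text{where }\omega=\min\{w_{n-1},\gamma\}\ge\beta\rho .
\end{equation}
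Write $d=w_{n-1}$. On $I_{n-1}\subset[0,\tau)$ the shift $\sigma(s)$ is a constant $\sigma'$ with $|\sigma'|\le d$. Divide $J=I_{n-1}+\sigma'$ into $M+1$ intervals of length $3R_0$. There are only $M$ pairs $(j,k)$. So, by Lemma \ref{Lmix}, some pair with $j\ne i$ is mixed on two of these intervals, say $K_1$ and a later one $K_2$. The set $F=\{r\in J:\oa_j(r)\ge k\}$ meets both of them.

Assume first that $\sigma'\ge0$, and let $F'=(F+[0,d])\cap J$. Take $r\in F'$ and $s=r-\sigma'$. The interval $[r-d,r]$ meets $F$ and is contained in $[s-d,s+d]$. Hence \eqref{dom} gives $\ua_j'(s)\ge\max\{k,\oa_j(r)\}$, and so
$$\langle\alpha_j'(s)\rangle-\langle\alpha_j(r)\rangle\ge\alpha_j(r)\{<k\}.$$
Since $e^{s-t}\ge e^{-2L}$, it suffices to show that $\int_{F'}\alpha_j\{<k\}\ge\omega$. If $K_2\subset F'$, the integral is at least $\gamma$. Otherwise there is $r_2\in K_2$ with $F\cap[r_2-d,r_2]=\emptyset$. As $F$ meets $K_1$, the number $r_1=\sup(F\cap(-\infty,r_2])$ is well defined, and $r_1\le r_2-d$. The interval $(r_1,r_1+d)$ lies in $F'$ and misses $F$, so the integral is at least $d$. If $\sigma'<0$, the same argument applies with $F'=(F-[0,d])\cap J$, with the direction of time reversed and $K_1,K_2$ exchanged. This proves \eqref{gain}.

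The term $p=1$ of $\Lambda$, when present, contributes $2C\beta\rho e^{L-t}=\rho e^{-t}/2$ to $2C\Lambda$. If $n\le1$, then $t<2L$, and \eqref{shift} with \eqref{fade} gives
$$\Theta_{i,k}(t,\sigma)+2C(t-\tau)\ge\tfrac12\rho e^{-2L}-2\kappa\rho\ge\tfrac14\rho e^{-2L}.$$
If $n\ge2$, the terms with $p\ge2$ contribute at most $2\theta\omega$ to $\Lambda$. Then \eqref{shift}, \eqref{fade} and \eqref{gain} give
$$\Theta_{i,k}(t,\sigma)+2C(t-\tau)\ge(ce^{-2L}-4C\theta)\,\omega-2\kappa\rho\ge\tfrac14c\beta\rho e^{-2L}.$$
Thus \eqref{cont} holds, and domination holds at all times.

Finally, take $\zeta=\eta/4$ and note that $\kappa\rho\le\eta/2$. Under the premises of \eqref{trap},
$$g(x(s))+h(s)<g(e_b)+\eta\quad\text{ and }\quad g(x'(t))+h'(t)>g(e_b)-\eta .$$
Lemma \ref{Lb} and \eqref{uniq} yield $\oa_i(s)\le B_i(b)\le\ua_i'(t)$. So \eqref{trap} holds, and Lemma \ref{Ltrap} completes the proof.
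\end{proof}

\section{The Proof of Main Results}\label{S5}

We begin by translating Proposition \ref{P1} into a comparison between games. The marginal payoffs of a game $v$ are denoted by $g^v$.

\begin{lem}\label{Lcomp}
Assume {\rm(H1)}. Let $v,v'$ be any games with $g^v\le g+\delta_1$ and $g^{v'}\ge g+\delta_2$ on $X$, where $\delta_1<\delta_2$. Then any fictitious plays of $v$ and $v'$, with the same version and the same prior, satisfy $\limsup\oa\le\liminf\ua'$.
\end{lem}

\begin{proof}
In continuous time, both processes are plays of $u$, with biases $h\le\delta_1$ and $h'\ge\delta_2$. So Proposition \ref{P1} applies with $T=0$.

In discrete time, note that $y\preceq y'$ implies $g^v(y)<g^{v'}(y')$. By Lemma \ref{Lb} and induction on $n$ (and on $i$ in the alternating version), we get $a^n\le a'^n$ and $x^n\preceq x'^n$ for all $n$. By Remark 2.1, the processes are plays of $u$ with $h\le\delta_1+o(1)$ and $h'\ge\delta_2-o(1)$. Proposition \ref{P1} applies with $T=t_n$ for large $n$.
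\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $p(\delta)$ be the coordinatewise minimum of $\liminf\ua$, and $q(\delta)$ the coordinatewise maximum of $\limsup\oa$, over all fictitious plays of $u^\delta$. By Lemma \ref{Lcomp},
$$p(\delta)\le q(\delta)\le p(\delta')\quad\text{ for }\delta<\delta'.$$
Hence $p:\mathbb R\to A$ is nondecreasing and has at most $M$ points of discontinuity. Near any other $\delta$, both $p$ and $q$ equal a constant $b$. Thus, for some $\lambda>0$, every fictitious play of $u^{\delta-2\lambda}$ and of $u^{\delta+2\lambda}$ settles at $b$, and $e_b$ is an equilibrium of these two games.

Let $v$ be any game with $|g^v-g-\delta|\le\lambda$ on $X$. Such games form a neighborhood of $u^\delta$. Comparing $v$ with $u^{\delta\pm2\lambda}$ by Lemma \ref{Lcomp}, we see that every fictitious play of $v$ settles at $b$. The same comparison by Lemma \ref{Lb} gives $\Best(g_i^v(e_b))=\{b_i\}$ for all $i$.
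\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\mathcal G$ consist of the games of $\mathcal S$ near which the asserted conclusion holds for all games. Then $\mathcal S\setminus\mathcal G$ is closed. The cone $\mathcal S$ is a union of parallel lines $\{u^\delta\}_{\delta\in\mathbb R}$. There are $|A|$ classical priors and two discrete versions. So, by Theorem \ref{T1}, each line meets $\mathcal S\setminus\mathcal G$ in at most $2M|A|$ points. Hence $\mathcal G$ is dense, and $\mathcal S\setminus\mathcal G$ is null by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Let $E$ be the set of initial beliefs from which some continuous fictitious play does not settle. By (H3) and \eqref{uniq}, a continuous fictitious play settles if and only if it enters the open $\eta$-neighborhood of a strict equilibrium. The plays are uniformly Lipschitz, and avoiding an open set is preserved under locally uniform limits. Hence $E$ is closed.

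Let $\mathbf v=(e_{m_i}-e_1)_i$. Take $x^0\in E$ and $x'^0=x^0+\lambda\mathbf v\in X$ with $\lambda>0$. Let $(x,\alpha)$ start from $x^0$ and not settle, and let $(x',\alpha')$ be any continuous fictitious play from $x'^0$. Put $x''(t)=x'(t)-\lambda e^{-t}\mathbf v$. Then $(x'',\alpha')$ is a play starting from $x^0$. By Lemma \ref{Lg}, its bias satisfies
$$h'(t)=g(x'(t))-g(x''(t))\ge c\lambda e^{-t}.$$
Proposition \ref{P2} with $\rho=\min\{c\lambda,\rho_0\}$ gives $\limsup\oa\le\liminf\ua'$. Moreover, $\liminf\ua\ne\limsup\oa$. So $\ell$ points of $E$ on a line parallel to $\mathbf v$ yield a strictly increasing sequence in $A$ with $\ell$ steps, and $\ell\le M$. By Fubini's theorem, $E$ is null.

\smallskip
(ii) Since $Z^n/n\to0$ almost surely, a process that settles does so at an equilibrium, which is strict by (H3). It therefore suffices to show that, for $p\ne q$ in $A$, the event
$$\Omega_0=\{\liminf a^n=p,\ \limsup a^n=q\}$$
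has probability zero. As in the nonconvergence theorems for stochastic algorithms (cf. \cite{Pem}), we use a push of the same size as the natural fluctuations.

Fix $H>0$, and let $\Gamma_n$ be the event that $|Z^r_{i,k}|\le Hr/\sqrt n$ for all $r\ge n$ and all $i,k$. The H\'ajek--R\'enyi inequality \cite{HR} for sums $Z^r$ of independent centered variables of unit variance reads
$$\PP\Big\{\sup_{r\ge n}|Z^r|/r\ge\lambda\Big\}\le\lambda^{-2}\Big(\frac1n+\sum_{r>n}\frac1{r^2}\Big).$$
It gives $\PP(\Gamma_n^c)\le2(M+N)/H^2$.

Let $\vartheta=9H/\kappa$. Let $\Psi_n$ be the map which adds $\vartheta k/\sqrt n$ to $\xi^r_{i,k}$ for $n\le r<2n$ and leaves the other variables unchanged. The squared Euclidean norm of this shift is $\vartheta^2\sum_{i,k}k^2$, which does not depend on $n$. The explicit Gaussian density and the Cauchy--Schwarz inequality give a constant $C_1$ such that
\begin{equation}\label{CM}
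\PP(\Psi_n^{-1}\mathcal B)\le C_1\PP(\mathcal B)^{1/2}\quad\text{for all events $\mathcal B$ and all }n.
\end{equation}

We claim that for large $n$,
\begin{equation}\label{empty}
\Omega_0\cap\Gamma_n\cap\Psi_n^{-1}\Omega_0=\emptyset .
\end{equation}
Take $\xi\in\Omega_0\cap\Gamma_n$, and mark by a prime the process driven by $\Psi_n\xi$. The two processes coincide up to stage $n$. Afterwards, each increment in $k$ of the noise term in \eqref{noisy} is strictly larger for the primed process. Lemmas \ref{Lg} and \ref{Lb} give $x^{2n}\preceq x'^{2n}$ by induction.

Regard both processes as plays on $[T,\infty)$ with $T=t_{2n}$, and put $\rho=\varepsilon\vartheta\sqrt n/(W+2n)$. For large $n$ we have $\varepsilon\vartheta/(3\sqrt n)\le\rho\le\rho_0$. By Remark 2.1, the bias of the first play is bounded by
$$\frac Cn+\frac{2\varepsilon H}{\sqrt n}\le\frac{3\varepsilon H}{\sqrt n}\le\kappa\rho .$$
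On $[t_r,t_{r+1})$, the bias of the second play consists of a term obeying the same bound and of the push $\varepsilon\vartheta\sqrt n/(W+r)\ge\rho e^{T-t}$. Proposition \ref{P2} yields $\liminf_r a'^r\ge q$. Since $p\le q$ and $p\ne q$, we get $\Psi_n\xi\notin\Omega_0$. This proves \eqref{empty}.

Choose events $\Omega_n$, depending only on $(\xi^r)_{r<n}$, with $\PP(\Omega_0\triangle\Omega_n)\to0$. Since $\Psi_n^{-1}\Omega_n=\Omega_n$, it follows from \eqref{CM} that $\PP(\Omega_0\triangle\Psi_n^{-1}\Omega_0)\to0$. Together with \eqref{empty}, this gives
$$\PP(\Omega_0)\le\limsup_{n\to\infty}\PP(\Gamma_n^c)\le2(M+N)/H^2 .$$
Letting $H\to\infty$ completes the proof.
\end{proof}

\section{Applications to a Coordination Game with Cycling Play}\label{S6}

In this section we construct the game of Theorem \ref{T3}, and then determine what small perturbations do to it. Both players have the ordered action set
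$$\{-z,-3,-2,-1,1,2,3,z\},\qquad z=1075.01 .$$
We call $\pm1,\pm2,\pm3$ the \textit{inner} actions, and $|s|$ the \textit{type} of an inner action $s$. Types are read modulo $3$. Let
$$\varphi(d)=0,\ 1,\ -2\quad\text{ for }\quad d\equiv0,\ 1,\ 2\pmod 3 .$$
This is a rock--paper--scissors payoff in which the loss exceeds the gain. Put $f(s,s')=\varphi(|s|-|s'|)$ if both actions are inner, and $f(s,s')=0$ otherwise. A player who chooses $s$ against $s'$ receives
\begin{equation}\label{game}
u(s,s')=7ss'+f(s,s')-10^7\,\mathbf 1_{\{|s|=z\}} .
\end{equation}

Theorem \ref{T3} is contained in the following proposition.

\begin{prop}\label{Pex}
The game \eqref{game} satisfies {\rm(H2)} and {\rm(H3)}. Simultaneous fictitious play with the first move $(z,-z)$ never meets a tie, and no limit point of its beliefs is an equilibrium.
\end{prop}

\begin{proof}
A mixed second difference of $7ss'$ is at least $7$, while one of $f$ is at least $-6$. This gives (H2). The actions $\pm z$ are strictly dominated by every inner action, so they are never chosen after the first move. The unique best reply to a pure action $s'$ is $3\operatorname{sgn}s'$, which gives (H3).

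Suppose that so far player $2$ has always chosen the negative of the action of player $1$. After $n$ further stages, let $S_n$ be the sum of all actions of player $1$, including the first move. Let $Q_n(j)$ be the sum of $\varphi(j-|s|)$ over the inner actions $s$ that player $1$ has chosen. The cumulative payoff of an inner action $s$ for player $1$ is
\begin{equation}\label{score}
-7sS_n+Q_n(|s|).
\end{equation}
Here $S_n\in\mathbb Z+0.01$ and $Q_n(j)\in\mathbb Z$. So the six numbers \eqref{score} are distinct modulo $1$, and there is no tie. Since $u(-s,-s')=u(s,s')$, player $2$ again chooses the negative of the action of player $1$. By induction this holds at all stages. The chosen action has the sign opposite to that of $S_n$, and its type maximizes $7j|S_n|+Q_n(j)$.

We first follow the initial stages. While $-3$ is played, $S_n=z-3n$ and $Q_n=(n,-2n,0)$. This continues as long as $14S_n>n$, that is, for $0\le n\le350$. Then $-1$ is played $20$ times: after $\ell\le20$ such stages,
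$$S_{351+\ell}=22.01-\ell,\qquad Q_{351+\ell}=(351,\,-702+\ell,\,-2\ell),$$
and type $1$ is the maximizer. Thus $S_{371}=2.01$ and $Q_{371}=(351,-682,-40)$.

From now on $|S_n|\le3$, because each step has size at most $3$ and the sign opposite to that of $S_n$. Put
$$V_n=\max_jQ_n(j),\qquad\Phi_n=\sum_j\big(V_n-Q_n(j)\big).$$
Then $\Phi_{371}=1424$. For $n\ge371$, the type $j$ chosen at stage $n$ satisfies
\begin{equation}\label{near}
Q_n(j)\ge V_n-42 .
\end{equation}

We claim that if $n\ge371$ and $\Phi_n\ge1424$, then $V_r\ge V_n-42$ for $n\le r\le n+168$. At stage $n$ the lowest type is at least $712$ below $V_n$. A difference of two entries of $Q$ changes by at most $3$ per stage, and $712-3\cdot168>42$. By \eqref{near}, the lowest type is not played during these stages. Call the other two types $j$ and $j+1$. As long as only $j$ is played, $Q(j)$ is constant and $Q(j+1)$ increases, so $V_r\ge V_n$. When $j+1$ is first played, \eqref{near} gives $Q(j+1)\ge V_n-42$. Playing $j$ or $j+1$ never decreases $Q(j+1)$. This proves the claim.

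The sum $\sum_jQ_n(j)$ decreases by one at each stage. The claim therefore gives $\Phi_{n+168}\ge\Phi_n+168-3\cdot42=\Phi_n+42$. By induction,
\begin{equation}\label{spread}
\liminf_{n\to\infty}\Phi_n/n\ge\tfrac14 .
\end{equation}

Now let $(x_1,x_2)$ be a limit point of the beliefs, and let $\pi$ be the distribution of types under $x_1$. The belief $x_2$ is the mirror image of $x_1$, is carried by the inner actions, and has mean zero. So an inner action $s$ earns $Q(|s|)$ against $x_2$, where
$$Q(j)=\sum_l\varphi(j-l)\pi_l$$
is the limit of $Q_n(j)/n$ along the corresponding subsequence. Suppose that $(x_1,x_2)$ is an equilibrium. Then $Q$ is maximal on $\supp\pi$. If $\supp\pi\subset\{j,j+1\}$, then $Q(j+1)>Q(j)$. This forces $\pi=e_{j+1}$, and then $Q(j+2)>Q(j+1)$, which is impossible. Hence $\pi$ has full support and $Q$ is constant, contradicting \eqref{spread}.
\end{proof}

The pure equilibria of \eqref{game} are $(3,3)$ and $(-3,-3)$. We keep the first move $(z,-z)$ and consider two perturbations.

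Case (i): the game $u^\delta$, where $\delta$ multiplies the rank of the action. In the cycling play, $S_n$ is bounded, so both players choose positive actions infinitely often. If $\delta>0$, Lemma \ref{Lcomp} shows that eventually both players choose only positive actions. For small $\delta$, the unique best reply to any belief close to one carried by positive actions is $3$. Hence the play settles at $(3,3)$. Symmetrically, it settles at $(-3,-3)$ for small $\delta<0$.

Case (ii): noisy fictitious play. By Theorem \ref{T2}(ii), the play settles at one of the two pure equilibria almost surely. Ties have probability zero, so exchanging the players and reversing all signs preserves the law of the process. It also interchanges the two equilibria. Hence each has probability $\frac12$.

These conclusions are collected in Table \ref{tab}.

\begin{table}[h]
\centering
\caption{Fictitious play in the game \eqref{game} with the first move $(z,-z)$.}\label{tab}
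\smallskip
\begin{tabular}{|c|c|}
\hline
Perturbation & Long-run behavior\\
\hline
none & no limit point is an equilibrium\\
small $\delta>0$ & settles at $(3,3)$\\
small $\delta<0$ & settles at $(-3,-3)$\\
noise of any size $\varepsilon>0$ & settles at $(3,3)$ or $(-3,-3)$, each with probability $\frac12$\\
\hline
\end{tabular}
\end{table}

\noindent\textbf{Remark 6.1.} The same game has nonconvergent continuous fictitious plays. Let both players start from the same belief on the inner actions, invariant under $s\mapsto-s$, and always put equal weights on the two actions of a best type. The means then stay zero, and the distribution of types follows the best reply dynamics of the payoff $\varphi$. This dynamics has a periodic orbit, the Shapley triangle (see \cite{GH}). By Theorem \ref{T2}(i), such behavior is confined to a null set of initial beliefs.

\end{document}
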